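\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tnu}{\widetilde{\nu}}
\newcommand{\scal}[2]{\langle #1\,|\,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Kerov's central limit theorem for lattice log-gases]{Kerov's central limit theorem for lattice\\ log-gases of any parameter $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the log-gas on the integers with interaction $\prod_{i<j}|\ell_i-\ell_j|^{\beta}$ has gaussian global fluctuations for every $\beta>0$, provided that its equilibrium measure has one band, on which the density is smooth with isolated critical points. In particular, Kerov's process, with variance multiplied by $2/\beta$, governs the poissonized measures on partitions proportional to $(\dim\lambda)^{\beta}$, and the analogous powers of the Schur-Weyl measures. No loop equation is known for these models. Instead, we insert blocks of steps in the boundary of a diagram at points where the limit shape has a rational slope, and we conclude by Poisson summation.
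\end{abstract}
\maketitle

A natural way to give a temperature to the Plancherel measure is to weight a partition $\lambda$ by $(\dim\lambda)^{\beta}$. One obtains the \textbf{$\beta$-Plancherel measures} of J. Baik and E. Rains (\cite{BR01}). In the coordinates $\ell_i=\lambda_i+N-i$, their poissonized versions are instances of the \textbf{lattice log-gas}
\begin{equation}\label{gas}
\proba_N[\ell_1>\cdots>\ell_N]\ \propto\ \prod_{i<j}(\ell_i-\ell_j)^{\beta}\,\prod_{i=1}^N e^{-\beta V_N(\ell_i)},\qquad \ell_i\in\Z.
\end{equation}
The law of large numbers for \eqref{gas} is known for all $\beta$, see \cite{Joh00,Fer08}, and \cite{HX26} for the $\beta$-Plancherel measures. The global fluctuations have been determined only in integrable cases. When $\beta=2$, they are gaussian for the Plancherel measure (\cite{Ker93,IO02}), for the Schur-Weyl measures (\cite{Mel10}) and for large classes of potentials (\cite{BD17,BGG17}). When $\beta=1$, the same holds for the Gelfand measure (\cite{Mel11}).\bigskip

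On the real line, K. Johansson proved the central limit theorem for all $\beta$ in \cite{Joh98}. On the lattice, the theorems with a general parameter concern other models: the Jack measures (\cite{DF16,DS19}) and the discrete $\beta$-ensembles (\cite{BGG17,BGG26}), in which the power $(\ell_i-\ell_j)^\beta$ is replaced by a ratio of Gamma functions. This replacement is what makes Nekrasov's loop equations available, see the introductions of \cite{BGG17} and \cite{GH19}. To our knowledge, the problem for \eqref{gas} itself has remained open. Its answer is not obvious, because a lattice can pin a logarithmically correlated interface. The closely related discrete gaussian chain with couplings $1/r^2$ is localized at low temperature (\cite{FZ91}), and the invariance principle of \cite{Gar23} for such chains assumes a high temperature.

We show here that \emph{the fluctuations of \eqref{gas} are gaussian at every temperature}, with Johansson's covariance, as soon as the equilibrium density really varies on its band. The hypotheses are listed in \S\ref{models}, and the result is Theorem \ref{global} in \S\ref{final}. It implies Kerov's theorem for the poissonized $\beta$-Plancherel and $\beta$-Schur-Weyl measures (Corollary \ref{kerov}). We center by the expectation, which we do not compute, and we do not treat partitions of an exactly prescribed size.\bigskip

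Our proof has some resemblance to the scheme followed by P.-L. M\'eliot in \cite[\S5-6]{Mel10}, after \cite{IO02}. An observable of diagrams is expanded around the limit shape, as a linear functional of the deviation plus a term that converges to a constant. This constant is eliminated without being computed, and the Chebyshev polynomials attached to the band reveal a limit that does not depend on the model. For general $\beta$ there is no formula for the expectations of polynomial observables, so we work with another observable: the ratio of the weights of two diagrams whose boundaries differ by a few inserted or deleted blocks. This is done in \S\ref{core}, the main step being Proposition \ref{constant}, which says that the uncomputed term is asymptotically deterministic. As a consequence, the Laplace transform of the fluctuations is a gaussian factor times a \emph{periodic} function. In \S\ref{farey}, we use Farey fractions to produce enough short periods to make this function constant. The a priori estimates are in \S\ref{energy} and \S\ref{moments}.

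Several classical ideas enter the proof. The insertions are a lattice substitute for the change of variables of \cite{Joh98}, and averaging over their position is in the spirit of Widom's method (\cite{Wid63}). The splitting of the energy is that of \cite{VK85}, and the maximum principle of \S\ref{energy} is the one used for Fekete points (\cite{AB02}). In \S\ref{moments} we run Maurey's argument (\cite{Mau91}) with the discrete Pr\'ekopa-Leindler inequality of \cite{KL19,HKS21}. Lemma \ref{poisson} is a version of the smoothing estimate for lattice gaussians (\cite{MR07}).\bigskip\bigskip

\section{Lattice log-gases and powers of the Schur-Weyl measures}\label{models}
We fix $\beta>0$ and $b>1$, and $N$ goes to infinity along values for which $bN$ is an integer. The particles of \eqref{gas} live on the sites $0,1,\ldots,bN-1$. We assume that there are a continuous function $V$ on $[0,b]$, a probability density $\rho:[0,b]\to[0,1]$ and an interval $I=(t_-,t_+)\subset[0,b]$, called the \textbf{band}, with the following properties.
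\begin{enumerate}[(H1)]
\item For a suitable constant, the function $U(t)=V(t)-\int\log|t-u|\,\rho(u)\,du-\mathrm{const}$ vanishes on $\overline I$. On each component of $[0,b]\setminus\overline I$, either $U>0$ and $\rho=0$, or $U<0$ and $\rho=1$.
\item On $I$, one has $0<\rho<1$, $\rho$ is $\mathscr{C}^2$, $V$ is $\mathscr{C}^3$, and the zeros of $\rho'$ are isolated.
\item One has $V_N(x)=NV(u/N)+O(\log N)$, uniformly in the site $x$ and in $u\in[x,x+1]$. Moreover, $V_N(x)=NV(x/N)+v_N(x/N)$ for $x/N\in I$, where $v_N'$ and $v_N''$ are bounded on compact subsets of $I$, uniformly in $N$.
\end{enumerate}
Thus $\rho$ is the constrained equilibrium density, and the Euler-Lagrange inequalities are strict off the closed band. Nothing is required of $\rho$ at the edges. The condition on $\rho'$ holds whenever $\rho$ is analytic and not constant on $I$.\bigskip

For $L>0$ and $c\geq0$, consider the probability measure on partitions of all sizes
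$$\mathrm{M}_{L,c,\beta}[\lambda]\ \propto\ \prod_{(i,j)\in\lambda}\left(\frac{L^2+cL\,(j-i)}{h(i,j)^2}\right)^{\beta/2},$$
where $h(i,j)$ is the hook length. If $c>0$, we take $L=cN$ with $N$ an integer, and $\lambda$ has at most $N$ rows. Conditionally on $|\lambda|=n$, this measure is proportional to $(\dim\lambda)^\beta$ when $c=0$. When $c>0$, it is proportional to the power $\beta/2$ of the Schur-Weyl measure of $(\C^N)^{\otimes n}$, and we call it the poissonized \textbf{$\beta$-Schur-Weyl measure}.

We write $u\mapsto\lambda(u)$ for the profile of $\lambda$ in the Russian convention; its slope is $-1$ exactly on the intervals $(\lambda_i-i,\lambda_i-i+1)$. We recall from \cite{Bia01} and \cite[\S2-3]{Mel10} that Biane's limit shape $\Omega_c$ has generating function
\begin{equation}\label{biane}
G_c(z)=\frac1z\exp\left(-\int_\R\frac{\Omega_c'(y)-\mathrm{sgn}(y)}{2(z-y)}\,dy\right)=\frac{2}{z+c+\sqrt{(z-c)^2-4}},
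\end{equation}
where the square root is equivalent to $z$ at infinity.

\begin{proposition}[Random partitions as lattice log-gases]\label{examples}
Conditionally on an event of probability $1-O(e^{-\eps L})$, with $\eps>0$, the coordinates $\ell_i=\lambda_i+N-i$ form under $\mathrm{M}_{L,c,\beta}$ a lattice log-gas that satisfies \textup{(H1)-(H3)}. Here $N=\lceil 3L\rceil$ if $c=0$. The band corresponds to the interval $(c-2,c+2)$ of the limit shape.
\end{proposition}

\begin{proof}
Erasing the first row of $\lambda$ preserves the other hooks and increases the other contents. Therefore,
\begin{equation}\label{tail}
\mathrm{M}_{L,c,\beta}[\lambda_1=j]\leq\left(\frac{(L^2+cLj)^{j}}{(j!)^2}\right)^{\beta/2},
\end{equation}
and for $c=0$ the same holds for the first column. So we may condition on $\lambda$ having at most $N$ rows and $(b-1)N$ columns, with $b=2$ if $c=0$, and with $b$ a large integer otherwise.

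By the dimension formulas of Frobenius and Weyl, one gets \eqref{gas} with $V_N(x)=\log x!-x\log L$ if $c=0$, and $V_N(x)=\frac12(\log x!-x\log(c^2N))$ if $c>0$. Stirling's expansion gives (H3), with respectively
$$V(t)=t\log t-t+t\log3\qquad\text{and}\qquad V(t)=\tfrac12(t\log t-t)-t\log c.$$
Let $a=\lim L/N$, $t=1+ay$ and $\rho(t)=(1-\Omega_c'(y))/2$. By \eqref{biane}, $\int\frac{\rho(u)\,du}{t-u}=\log(t\,G_c(y)/a)$ off the real axis. Hence, in both cases,
$$U'(t)=-\log\big(|G_c(y+\I0)|\sqrt{1+cy}\,\big).$$
Now, $1/G_c(y)$ is a root of $X^2-(y+c)X+(1+cy)$. If $|y-c|<2$, the two roots are conjugate. So $U'=0$, and $\cos\pi\rho=(y+c)/(2\sqrt{1+cy})$, which gives (H2). If $|y-c|>2$, the roots are real and of the same sign, and $1/G_c$ is the one of larger modulus, except when $c>1$ and $y<c-2$. It follows that $U>0$ and $\rho=0$ on the right of the band. On its left, $U<0$ and $\rho=1$ if $c<1$, whereas $U>0$ and $\rho=0$ if $c>1$. For $c=1$ one has $t_-=0$.
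\end{proof}\bigskip

\section{The energy near the equilibrium measure}\label{energy}
We identify a configuration with the function $\nu=\sum_i\mathbf 1_{[\ell_i,\ell_i+1)}$, and also with the binary word $(\nu(x))_{x\in\Z}$. Its \textbf{deviation} $D$ and its linear functionals are defined by
$$\delta(u)=\nu(u)-\rho(u/N),\qquad D(u)=\int_{-\infty}^u\delta,$$
$$X_f=\int f(u/N)\,\delta(u)\,du=-\int_0^bf'(t)\,D(Nt)\,dt.$$
Here $f$ belongs to the Sobolev space $H^1=H^1([0,b])$. We say that $\nu$ is \textbf{$M$-rigid} if $\|D\|_\infty\leq M$.

Let us parametrize the band by $t=\frac{t_++t_-}2+\frac{t_+-t_-}2\cos\theta$, and expand $f=\sum_{k\geq0}f_k\cos k\theta$ in Chebyshev polynomials. The bilinear form
$$\scal fg=\frac12\sum_{k\geq1}k\,f_k\,g_k$$
satisfies $\scal ff\leq C\|f'\|^2_{L^2(I)}$. For $s\in H^1(\R)$ supported in $\overline I$, we set
$$g_s(t)=-\int\log|t-u|\,s'(u)\,du.$$
As $g_s'$ is a multiple of the Hilbert transform of $s'$, the map $s\mapsto g_s$ is continuous with values in $H^1$. Moreover,
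\begin{equation}\label{cheb}
\scal f{g_s}=\int f s',\qquad\scal{g_s}{g_s}=\frac12\iint\left(\frac{s(t)-s(u)}{t-u}\right)^2dt\,du.
\end{equation}
The first identity comes from $-\log|2\cos\theta-2\cos\theta'|=\sum_{k\geq1}\frac2k\cos k\theta\cos k\theta'$, and the second one then follows by Fourier transform.\bigskip

Set $Q(\delta_1,\delta_2)=-\iint\log(|u-v|/N)\,\delta_1(u)\,\delta_2(v)\,du\,dv$. If one spreads each particle over its unit cell and expands around $\rho$, one obtains $\proba_N[\nu]\propto e^{-\beta H(\nu)}$, with
\begin{equation}\label{split}
H(\nu)=\frac12Q(\delta,\delta)+\int NU(u/N)\,\delta(u)\,du+\sum_iW_N(\ell_i)-\sum_{i<j}S(\ell_i-\ell_j),
\end{equation}
where $W_N(x)=V_N(x)-N\int_x^{x+1}V(u/N)\,du$ and
$$S(j)=-\iint_{[0,1]^2}\log\left|1+\frac{u-v}j\right|du\,dv=\frac1{12j^2}+O(j^{-4}).$$
The first term of \eqref{split} equals $\frac14\int_\R\mathcal E(x)\,dx$, where the \textbf{local energy} is
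$$\mathcal E(x)=\int_\R\left(\frac{D(x+u)-D(x)}u\right)^2du.$$
All our auxiliary scales are powers of $\Lambda=\lceil\log N\rceil$:
$$M_0=\Lambda^3,\qquad K=\Lambda^8,\qquad M=\Lambda^9,\qquad R_1=\Lambda^{20},\qquad R_2=\Lambda^{50}.$$

\begin{proposition}[Rigidity of the deviation]\label{rigid}
Fix $\eps>0$. With probability going to $1$, the configuration is $M_0$-rigid, and $D(Nt)=0$ whenever $\mathrm{dist}(t,I)\geq\eps$.
\end{proposition}

\begin{proof}
The potential $\varphi(z)=-\int\log|z-v|\,\delta(v)\,dv$ is continuous on the Riemann sphere and vanishes at infinity, because $\int\delta=0$. Put $\Phi(u)=\varphi(u)+NU(u/N)$. By (H3) and since $|\delta|\leq1$, this function varies by $O(\log N)$ on a cell. So, moving a particle from the cell of $v$ to the empty cell of $u$ changes $H$ by $\Phi(u)-\Phi(v)+O(\log N)$.

For two given cells this operation is injective. The probability that it is possible and lowers $H$ by more than $\frac3\beta\log N$ is therefore at most $N^{-3}$. Hence, with probability $1-O(1/N)$, there is a number $m$ such that $\Phi\leq m+C\log N$ on the occupied cells and $\Phi\geq m-C\log N$ on the empty cells.

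The support of the positive part of $\delta$ lies in the closed occupied cells, and $U\geq0$ on it. Off this support, $\varphi$ is subharmonic. By the maximum principle, $\varphi\leq m+C\log N$ everywhere, and symmetrically $\varphi\geq m-C\log N$. Looking at infinity, one sees that $m$ and $\|\varphi\|_\infty$ are $O(\log N)$. Consequently $NU\leq O(\log N)$ on the occupied cells and $NU\geq-O(\log N)$ on the empty ones. By (H1), this gives the second assertion.

Finally, $F(z)=\int\log(z-v)\,\delta(v)\,dv$ is holomorphic in the upper half-plane, with $\mathrm{Re}\,F=-\varphi$, $\mathrm{Im}\,F(u+\I0)=-\pi D(u)$ and $F(\infty)=0$. The bound on $\varphi$ gives $|F'(u+\I y)|\leq C(\log N)/y$. We use this for $1\leq y\leq N^2$, and the trivial bounds $C\log(N/y)$ for $y\leq1$ and $CN^2/y^2$ for $y\geq N^2$. Integration in $y$ yields $D=O(\log^2N)$.
\end{proof}

\begin{lemma}\label{local}
For $t\in I$, there is a constant $C$ such that, with probability going to $1$, every interval $J$ of length $R_1$ with integer endpoints within $2R_2$ of $Nt$ contains a point where $\mathcal E\leq C$.
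\end{lemma}

\begin{proof}
Let $\nu$ be $M_0$-rigid. We rearrange its particles in $J$ so that the new deviation stays within $2$ of the affine interpolation of $D$ between the endpoints of $J$. This can be done by rounding, because $\rho(u/N)+O(M_0/R_1)$ lies in $(0,1)$ on $J$. Call $\nu^J$ the result.

In $\iint(D(u)-D(v))^2(u-v)^{-2}\,du\,dv$, the pairs outside $J$ are not affected. The pairs with exactly one point in $J$ contribute $O(M_0^2\log N)$ for both configurations, and the pairs inside $J$ contribute $O(R_1)$ for $\nu^J$. The other terms of \eqref{split} change by $O(R_1)$. So,
$$H(\nu)-H(\nu^J)\geq\frac14\int_J\mathcal E-C'R_1.$$
Since $\nu\mapsto\nu^J$ is at most $2^{R_1}$-to-one, the probability that $\nu$ is $M_0$-rigid and $\int_J\mathcal E>CR_1$ is at most $e^{-R_1}$ for $C$ large. There are only $O(R_2)$ intervals.
\end{proof}\bigskip

\section{Exponential moments of the linear functionals}\label{moments}
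We shall use the following \textbf{discrete Pr\'ekopa-Leindler inequality}, see \cite{KL19,HKS21}. If $F_1,\ldots,F_4$ are non-negative functions on $\Z^n$ such that
$$F_1(h)\,F_2(h')\leq F_3\left(\left\lfloor\tfrac{h+h'}2\right\rfloor\right)F_4\left(\left\lceil\tfrac{h+h'}2\right\rceil\right)$$
for all $h,h'$, the roundings being taken coordinatewise, then $\sum F_1\sum F_2\leq\sum F_3\sum F_4$. In the sequel, $\nu$ and $\nu'$ are independent with law $\proba_N$, and $Y_f=X_f(\nu)-X_f(\nu')$.

\begin{proposition}[A priori bounds on the fluctuations]\label{apriori}\
\begin{enumerate}
\item For a function $F$ on the sites, let $\|F\|^2=N\sum_x(F(x)-F(x-1))^2$. Then
$$\log\esper\Big[e^{\sum_iF(\ell_i)-\sum_iF(\ell_i')}\Big]\leq C(\|F\|+\|F\|^2).$$
In particular, $\log\esper[e^{Y_f}]\leq C(\|f'\|_2+\|f'\|_2^2)$.
\item Let $t_0\in I$ and $f_r(t)=\arctan\big(\frac{t-t_0}r\big)/\log\frac1r$. For any real $z$,
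$$\lim_{r\to0}\,\limsup_{N\to\infty}\,\esper[e^{zY_{f_r}}]=1.$$
\end{enumerate}
\end{proposition}

\begin{proof}
We encode $\nu$ by the integers $h(x)=\sum_{y<x}\nu(y)$. If $h$ and $h'$ come from configurations, so do the two roundings $h_-$ and $h_+$ of $(h+h')/2$.

Up to an affine function of $h$, the energy in \eqref{gas} is $\frac12\sum_{x,y}k(x-y)\,\nu(x)\,\nu(y)$, where $k(j)=-\log|j|$ and $k(0)=2$. For a finitely supported $d:\Z\to\Z$, summation by parts gives
$$\sum_{x,y}k(x-y)\,\nabla d(x)\,\nabla d(y)=\sum_{x<y}J(y-x)\,(d(x)-d(y))^2,$$
with $J(j)=k(j+1)+k(j-1)-2k(j)\geq j^{-2}$ for $j\geq1$. Take $d=h-h'$. Then $h_++h_-=h+h'$, and $h_+-h_-$ is the indicator of the set where $d$ is odd. By the parallelogram identity,
\begin{align*}
H(h)+H(h')-H(h_-)-H(h_+)&=\frac14\sum_{x<y}J(y-x)\big((d(x)-d(y))^2-\mathbf 1_{d(x)-d(y)\text{ odd}}\big)\\
&\geq\frac18\,\mathcal D(d),
\end{align*}
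where $\mathcal D(d)$ is the sum of $\big(\frac{d(x)-d(y)}{x-y}\big)^2$ over the pairs $x<y$ with $|d(x)-d(y)|\geq2$. We apply the Pr\'ekopa-Leindler inequality with $F_{1},F_2=\proba_N\,e^{\pm\sum F(\ell_i)}$, and with $F_3,F_4$ multiples of $\proba_N$. The logarithm in (1) is thus at most
\begin{equation}\label{sup}
\sup_d\left(\sum_x|F(x)-F(x-1)|\,|d(x)|-\frac\beta8\,\mathcal D(d)\right),
\end{equation}
the supremum being taken over the functions $d$ supported in $(0,bN)$. The pairs with $y\geq bN$ already give $\mathcal D(d)\geq\frac1{4bN}\sum_xd(x)^2\,\mathbf 1_{|d(x)|\geq2}$. One gets (1) by optimizing each $d(x)$ separately. For $Y_f$, one takes for $F$ the cell averages of $f(\cdot/N)$.

For (2), fix an integer $T\geq2$. Let $A_0$ be an interval of at least $rN$ integers that meets $[0,bN]$. Let $A_{i+1}$ be the interval of $T|A_i|$ integers that follows $A_i$. On $A_i\times A_{i+1}$, one has $(y-x)^2\leq4T|A_i||A_{i+1}|$. So the averages of $|d|$ over $A_i$ and $A_{i+1}$ differ by at most $1$ plus $4T$ times the contribution of $A_i\times A_{i+1}$ to $\mathcal D(d)$. These sets of pairs are disjoint, and $d$ vanishes on $A_i$ after $3+\log_T(b/r)$ steps at most. Hence,
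$$\frac1{|A_0|}\sum_{x\in A_0}|d(x)|\leq3+\log_T(b/r)+4T\,\mathcal D(d).$$
The kernel $r/((t-t_0)^2+r^2)$ is at most $C\sum_{j\geq0}2^{-j}\chi_j$, where $\chi_j$ is the uniform density on $[t_0-2^jr,t_0+2^jr]$. For $zf_r$ and $N$ large, the sum in \eqref{sup} is therefore at most
$$C|z|\left(\frac1{\log T}+\frac{1+T\,\mathcal D(d)}{\log(1/r)}\right).$$
We let $r\to0$, and then $T\to\infty$. The lower bound in (2) is Jensen's inequality.
\end{proof}\bigskip

By Jensen's inequality, the first bound also holds for $X_f-\esper[X_f]$, and by homogeneity $\mathrm{Var}(X_f)\leq C\|f'\|_2^2$. Since $H^1$ is separable, any sequence of values of $N$ has a subsequence along which the variables $X_f-\esper[X_f]$ converge jointly in law, with all their exponential moments, to centered variables $\mathcal X_f$ that are linear in $f$. We fix such a subsequence until the proof of Theorem \ref{global}. We denote by $\mathcal Y$ the difference of two independent copies of $\mathcal X$, and we set
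$$\Psi(f)=\esper[e^{\mathcal Y_f}]\;e^{-\scal ff/\beta}.$$
This function is continuous on $H^1$. It only depends on the restriction of $f'$ to $I$. Indeed, $\mathcal X_f=0$ if $f'$ vanishes near $\overline I$, by Proposition \ref{rigid}, and then also if $f'$ vanishes on $I$, by continuity. Our goal is to show that $\Psi=1$.\bigskip\bigskip

\section{Insertion of blocks at rational densities}\label{core}
Let $t_1<\cdots<t_m$ be points of $I$, and let $p_i,q_i$ be non-zero integers such that
$$\rho(t_i)=\frac{p_i}{q_i},\qquad\sum_ip_i=\sum_iq_i=0.$$
The associated \textbf{admissible shift} is the function
$$s(t)=\sum_{i\,:\,t_i<t}\big(p_i-q_i\,\rho(t)\big).$$
It is continuous, piecewise $\mathscr C^2$ and supported in $[t_1,t_m]$. Throughout this section, these data are fixed and the constants may depend on them. We write $g=g_s$ and $\gamma=\scal gg$.

For a non-zero integer $\kappa$, a \textbf{move of type $\kappa s$} edits the word $\nu$ at $m$ places, the $i$-th one within $2R_2$ of $Nt_i$. At this place, a block of $|\kappa q_i|$ letters that contains $|\kappa p_i|$ particles is inserted if $\kappa q_i>0$, and deleted if $\kappa q_i<0$. The letters on its right are translated accordingly. The result $\tnu$ is again a configuration of $N$ particles, and it agrees with $\nu$ before the first place and after the last one.

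\begin{example}
For the $\beta$-Plancherel measure, take the three points where $\rho$ equals $1/2$, $2/5$ and $1/3$. One inserts in the boundary of the diagram two steps with one descent, then deletes five steps with two descents, and finally inserts three steps with one descent. The corresponding shift is the tent $s=\max(0,\min(1-2\rho,3\rho-1))$, of height $1/5$. Thus, an operation on the lattice translates the deviation by a continuous function with non-integer values.
\end{example}

Let us first isolate the local part of the cost of an insertion. Suppose that a block $B$ of length $q$ with $p$ particles is inserted at the origin in $\nu$, and that $\delta_B=(B-p/q)\mathbf 1_{[0,q)}$ is inserted in $\delta$. Let $\delta^\tau$ be the function $\delta$ with its right half translated by $q$. Then $\frac12Q(\delta,\delta)-\sum_{i<j}S(\ell_i-\ell_j)$ increases by
\begin{equation}\label{cost}
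\begin{split}
E={}&e_0(B)-\iint_{u<0<v}\log\left(1+\frac q{v-u}\right)\delta(u)\,\delta(v)\,du\,dv+Q(\delta_B,\delta^\tau)\\
&-\sum_{x<0\leq y}\big(S(y-x+q)-S(y-x)\big)\,\nu(x)\,\nu(y)-S_B.
\end{split}
\end{equation}
Here $S_B$ is the sum of $S$ over the pairs of particles with exactly one member in the block. The term $e_0(B)$ is $\frac12Q(\delta_B,\delta_B)$ minus the sum of $S$ over the pairs inside the block, so it only depends on $B$.

The \textbf{context} of the block is the word $w$ formed by $B$ and the $R_1$ letters on each side of it. We define $e(w)$ by formula \eqref{cost}, with $\delta$ replaced by $\nu-p/q$, and with all sums and integrals restricted to the context. Finally, we call a function $f$ \textbf{tame} if $f'\in L^2(\R)$ and $\|f'(\cdot+\eps)-f'\|_2=O(|\eps|^{1/2})$. Compactly supported $\mathscr C^2$ functions are tame. So is $g$, because $s$ is tame and the Hilbert transform commutes with translations.

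\begin{lemma}\label{move}
Let $\tnu$ be obtained from an $M$-rigid configuration $\nu$ by a move of type $\kappa s$, with $|\kappa|\leq K$. Then $\|D\|_\infty$ increases by $O(|\kappa|)$ at most, and for $f$ tame,
\begin{equation}\label{shift}
X_f(\tnu)=X_f(\nu)+\kappa\scal fg+O(N^{-1/3}).
\end{equation}
Moreover, there is a deterministic number $c_N$ such that
\begin{equation}\label{expansion}
H(\tnu)-H(\nu)=\kappa X_g(\nu)+\frac{\kappa^2\gamma}2+\kappa c_N+\sum_{i=1}^m\mathrm{sgn}(\kappa q_i)\,E_i+O(N^{-1/3}),
\end{equation}
where the terms $E_i$ satisfy the following estimates.
\begin{enumerate}
\item If $|\kappa|=1$, then $E_i=e(w_i)+O(M^2/R_1)$, where $w_i$ is the context of the $i$-th block.
\item If $\nu$ is $M_0$-rigid, and if each inserted block is taken from an $M_0$-rigid configuration within $2R_2$ of the same point $Nt_i$, then $E_i=e_0(B_i)+O(M_0^2\log N)$, where $B_i$ is the $i$-th block.
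\end{enumerate}
\end{lemma}

\begin{proof}
A function bounded by $1$, supported in an interval of length $O(N)$ and with primitive $O(M)$ has a logarithmic potential $O(M\log N)$ there. So, at the price of errors $N^{-1+o(1)}$ in $D$, $X_f$ and $Q(\delta,\delta)$, we may replace $\rho(\cdot/N)$ by the function $\bar\rho$ that equals $\rho(t_i)$ within $3R_2$ of each $Nt_i$, and is unchanged elsewhere. All the blocks are then exactly neutral.

Let us edit $\bar\rho$ in the same way as $\nu$, inserting the constants $\rho(t_i)$, and call the result $\bar\rho+\sigma$. Then $\widetilde\delta=\delta^\flat+\sigma$, where $\delta^\flat$ is obtained from $\delta$ by inserting or deleting the functions $\delta_{B_i}$. Between two consecutive places, $\sigma(u)=\bar\rho(u-\kappa(q_1+\cdots+q_i))-\bar\rho(u)$, and near the places $\sigma=O(R_2/N)$. By Taylor's formula,
\begin{equation}\label{sigma}
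\|N\sigma(N\,\cdot)-\kappa s'\|_2\leq N^{-1/2+o(1)}.
\end{equation}
Outside the inserted blocks, the primitive of $\delta^\flat$ consists of pieces of $D$ translated by $O(|\kappa|)$. This proves the assertion on $\|D\|_\infty$. After an integration by parts, it also shows that $\int f(u/N)\,(\delta^\flat-\delta)(u)\,du=O(M(R_2/N)^{1/2})$ for $f$ tame. With \eqref{sigma} and \eqref{cheb}, one gets \eqref{shift}.

In the same way, \eqref{sigma} and the boundedness of the Hilbert transform give
$$Q(\delta^\flat,\sigma)=\kappa X_g(\nu)+O(N^{-1/3}),\qquad Q(\sigma,\sigma)=\kappa^2\gamma+O(N^{-1/3}).$$
The move takes place over a compact subset of $I$, where $U=0$. On this subset, by (H2) and (H3), $W_N(x)$ is up to $O(N^{-2})$ the cell average of a function of $u/N$ whose first two derivatives are bounded uniformly in $N$. So \eqref{shift} applies to the third term of \eqref{split}, and this defines $c_N$. It remains to pass from $\delta$ to $\delta^\flat$, and to account for the term in $S$. We perform the $m$ edits one after the other, reading a deletion as an insertion backwards. This gives \eqref{expansion}, each $E_i$ being of the form \eqref{cost} for an intermediate function $\delta$.

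In case (1), $q$ is fixed and the intermediate functions have primitives $O(M)$. For $j\leq2$, the $j$-th derivative of $\log(1+q/u)$ is $O(u^{-1-j})$, and the same holds at infinity for the potential of the neutral function $\delta_B$. Besides, $S(j+q)-S(j)=O(j^{-3})$. Integrating by parts in each variable, one sees that the terms of \eqref{cost} involving a point outside the context add up to $O(M^2/R_1)$.

In case (2), the intermediate functions and the $\delta_{B_i}$ have primitives $O(M_0)$. If two such functions are supported on opposite sides of a point, then integrating by parts from this point bounds their pairing $Q$ by
$$CM_0^2+C\iint_{[0,2bN]^2}\frac{\min(u,M_0)\min(v,M_0)}{(u+v)^2}\,du\,dv=O(M_0^2\log N).$$
The second and third terms of \eqref{cost} are sums of such pairings, and the last two terms are $O(\log N)$.
\end{proof}\bigskip

The terms $e(w_i)$ are random and do not go to zero, so we shall average over the places. Given a constant $C_0$, we call a context \textbf{light} if $|e(w)|\leq C_0$. We consider blocks of $|q_i|$ letters with $|p_i|$ particles, at places within $R_2$ of $Nt_i$, and we set:
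\begin{align*}
A_i(\nu)&=\text{sum of }e^{-\beta e(w)}\text{ over the insertions in }\nu\text{ that create a light context }w,\\
A_i^*(\nu)&=\text{number of places where }\nu\text{ contains such a block with a light context}.
\end{align*}
Each place contributes $O(1)$ to these sums, and its contribution depends on $O(R_1)$ neighbouring letters only. Therefore:
\begin{equation}\label{stable}
\text{a move of type }\kappa s\text{ with }|\kappa|\leq K\text{ changes each }A_i\text{ and }A_i^*\text{ by }O(R_1).
\end{equation}

\begin{lemma}\label{light}
If $C_0$ is large enough, then with probability going to $1$ the configuration is \textbf{typical}, meaning that it is $M_0$-rigid and that all the $A_i$ and $A_i^*$ are at least $\Lambda^{29}$.
\end{lemma}

\begin{proof}
Put $\Delta(u)=D(x+u)-D(x)$. For an insertion at $x$, the double integral in \eqref{cost} is bounded, after integration by parts, by
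$$2q\iint_{u,v>0}\frac{|\Delta(-u)\,\Delta(v)|}{(u+v)^3}\,du\,dv\leq q\,\mathcal E(x).$$
Similarly $Q(\delta_B,\delta^\tau)=O(1+\mathcal E(x))$, and the other terms are bounded. So, for an $M_0$-rigid configuration, $|e(w)|\leq C(1+\mathcal E(x))$.

As $D$ is $1$-Lipschitz, one has $\mathcal E(x')\leq C(\mathcal E(x)+|x-x'|)$. For the same reason, deleting a block at $x$ leaves there a local energy $O(1+\mathcal E(x))$. Hence the bound on $e(w)$ also holds for deletions.

Let $q=|q_i|$ and $p=|p_i|$. The number of particles in $[x',x'+q)$ changes by at most $1$ when the integer $x'$ increases by $1$. If it differs from $p$ for all $x'\in[x,x+T]$, with $T$ a large constant, then it stays on one side of $p$. In that case $|\Delta|$ grows linearly on $[0,T]$, and $\mathcal E(x)\geq T/C$. Thus, each point given by Lemma \ref{local} is at bounded distance from a place where a light deletion and a light insertion are both possible. There are at least $R_2/(CR_1)=\Lambda^{30}/C$ such places.
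\end{proof}

We fix such a constant $C_0$. A move of type $\pm s$ is called light if its $m$ contexts are light and its places are within $R_2$ of the points $Nt_i$. Its \textbf{weight} is the product of the factors $e^{-\beta e(w_i)}$ over its insertions. The total weights of the light moves of types $s$ and $-s$ from $\nu$ are
$$T_+(\nu)=\prod_{q_i>0}A_i(\nu)\prod_{q_i<0}A_i^*(\nu),\qquad T_-(\nu)=\prod_{q_i>0}A_i^*(\nu)\prod_{q_i<0}A_i(\nu).$$
We set $Z=T_+/T_-$, and we denote by $P_\pm(\nu,\cdot)$ the law of the result of a light move of type $\pm s$ chosen proportionally to its weight. Let $\mathscr G$ be the set of $M$-rigid configurations for which all the $A_i$ and $A_i^*$ are at least $\Lambda^{29}/2$.

\begin{lemma}\label{transfer}
Uniformly in the configuration $\tnu$, and for both signs,
$$\sum_{\nu\in\mathscr G}\proba_N[\nu]\;Z(\nu)^{\pm1}\,e^{-\beta(\pm X_g(\nu)\pm c_N+\gamma/2)}\,P_\pm(\nu,\tnu)\leq(1+o(1))\,\proba_N[\tnu].$$
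\end{lemma}

\begin{proof}
Take the sign $+$. A light move from $\nu$ to $\tnu$, of weight $\omega$, has a reverse move of type $-s$ with the same contexts, in which insertions and deletions are exchanged. Let $\omega^*$ be the weight of the latter. By Lemma \ref{move},
$$\proba_N[\nu]\;e^{-\beta(X_g(\nu)+c_N+\gamma/2)}\,\omega=(1+o(1))\,\proba_N[\tnu]\,\omega^*.$$
Moreover $Z(\nu)/T_+(\nu)=1/T_-(\nu)=(1+o(1))/T_-(\tnu)$, by \eqref{stable}. Distinct moves that end at $\tnu$ have distinct reverses, whose places are within $R_2+O(1)$ of the points $Nt_i$. So their weights $\omega^*$ add up to at most $(1+o(1))\,T_-(\tnu)$. The other sign is symmetric.
\end{proof}\bigskip

We have no formula for $Z$, and a priori it could stay random in the limit, for instance if several microscopic phases coexisted. To exclude this, we compare two ways of producing the shift $Ks$. With $K$ light moves, one collects a factor $Z^K$. With a single move and long blocks, the local factor essentially depends on the blocks alone, and it cancels if they are exchanged between two copies of the gas.

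\begin{proposition}[The averaged local factor is deterministic]\label{constant}
For two independent configurations, $Z(\nu)/Z(\nu')$ converges to $1$ in probability.
\end{proposition}

\begin{proof}
Fix $\eps>0$, and let $\mathscr A$ be the set of pairs of typical configurations such that $Z(\nu)\geq(1+\eps)Z(\nu')$. By symmetry, it suffices to show that $\proba_N^{\otimes2}[\mathscr A]\to0$.

A typical configuration contains a block of $K|q_i|$ letters with exactly $K|p_i|$ particles at a place within $R_1$ of $Nt_i$. Otherwise, the sliding argument of Lemma \ref{light} would make $D$ vary by at least $R_1/(CK)$, which is much larger than $M_0$. If $q_i>0$, we cut the first such block out of $\nu$, and we insert it in $\nu'$ at $\lfloor Nt_i\rfloor$. If $q_i<0$, we do the converse. This maps $(\nu,\nu')\in\mathscr A$ to a pair $(\nu_0,\nu_0')$, by moves of types $-Ks$ and $Ks$. The map can be inverted if the places are known, so it is at most $(3R_1)^m$-to-one. In \eqref{expansion}, the terms $e_0(B_i)$ and $c_N$ cancel between the two copies, and $M_0^2\log N=o(K)$. With $Y=X_g(\nu)-X_g(\nu')$, one obtains
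\begin{equation}\label{long}
\proba_N[\nu_0]\,\proba_N[\nu_0']=\proba_N[\nu]\,\proba_N[\nu']\;e^{\beta KY-\beta K^2\gamma+o(K)}.
\end{equation}

From $(\nu_0,\nu_0')$, we now run for $K$ steps the Markov chain $(\nu_j,\nu_j')$ with kernel $P_+\otimes P_-$. Along the way, $\|D\|_\infty$ stays $O(K)=o(M)$, and the $A_i$ and $A_i^*$ change by $O(KR_1)=o(\Lambda^{29})$. So all these configurations are in $\mathscr G$. By \eqref{stable} and \eqref{shift}, uniformly in $j\leq K$,
$$\frac{Z(\nu_j)}{Z(\nu_j')}\geq1+\eps-o(1),\qquad X_g(\nu_j)-X_g(\nu_j')=Y-2(K-j)\gamma+o(1).$$
Since $\sum_{j<K}(2(K-j)-1)=K^2$, every trajectory satisfies
\begin{equation}\label{short}
\Pi=\prod_{j=0}^{K-1}\frac{Z(\nu_j)}{Z(\nu_j')}\,e^{-\beta(X_g(\nu_j)-X_g(\nu_j')+\gamma)}\geq(1+\eps)^K\,e^{-\beta KY+\beta K^2\gamma-o(K)}.
\end{equation}
On the other hand, by Lemma \ref{transfer}, one step of the chain weighted by the corresponding factor of $\Pi$ sends a measure carried by $\mathscr G^2$ and bounded by $C\,\proba_N^{\otimes2}$ to a measure bounded by $(1+o(1))\,C\,\proba_N^{\otimes2}$. After $K$ steps,
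$$\sum_{(\nu,\nu')\in\mathscr A}\proba_N[\nu_0]\,\proba_N[\nu_0']\;\esper[\Pi\mid\nu_0,\nu_0']\leq(3R_1)^m(1+o(1))^K=e^{o(K)}.$$
By \eqref{long} and \eqref{short}, the left-hand side is at least $(1+\eps)^Ke^{-o(K)}\,\proba_N^{\otimes2}[\mathscr A]$, whence the result.
\end{proof}

\begin{theorem}[Periodicity of the normalized Laplace transform]\label{periodic}
For any admissible shift $s$ and any $f\in H^1$, one has $\Psi(f+\beta g_s)=\Psi(f)$.
\end{theorem}

\begin{proof}
Let $f$ be smooth. We multiply the two inequalities of Lemma \ref{transfer}, with the sign $+$ for $\nu$ and the sign $-$ for $\nu'$, and we sum them against $e^{X_f(\tnu)-X_f(\tnu')}$. By \eqref{shift},
$$\esper\left[\mathbf 1_{\nu,\nu'\in\mathscr G}\;\frac{Z(\nu)}{Z(\nu')}\;e^{Y_{f-\beta g}}\right]e^{2\scal fg-\beta\gamma}\leq(1+o(1))\,\esper[e^{Y_f}].$$
One has $\scal{f-\beta g}{f-\beta g}/\beta=\scal ff/\beta-2\scal fg+\beta\gamma$. So Lemma \ref{light}, Proposition \ref{constant} and Fatou's lemma give $\Psi(f-\beta g)\leq\Psi(f)$. This extends to all $f\in H^1$ by continuity. As $-s$ is admissible too, there is equality.
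\end{proof}\bigskip

\section{Farey tents and Poisson summation}\label{farey}
Admissible shifts can only be multiplied by integers. The next lemma allows real multiples, with an error that is exponentially small when the shift has a small norm.

\begin{lemma}\label{poisson}
Let $s$ be an admissible shift such that $\gamma=\scal{g_s}{g_s}\leq1/\beta$. For any $f\in H^1$ and any real $x$,
$$|\log\Psi(f+xg_s)-\log\Psi(f)|\leq5\,e^{-\pi^2/(\beta\gamma)}.$$
\end{lemma}

\begin{proof}
The function $\psi(x)=\Psi(f+x\beta g_s)$ extends to an entire function, which has period $1$ by Theorem \ref{periodic}. The definition of $\Psi$ shows that $|\psi(x+\I y)|\leq\psi(x)\,e^{\beta\gamma y^2}$. By moving the contour of integration, one bounds its Fourier coefficients:
$$|\widehat\psi(j)|\leq\widehat\psi(0)\,\inf_{y>0}e^{-2\pi|j|y+\beta\gamma y^2}=\widehat\psi(0)\,e^{-\pi^2j^2/(\beta\gamma)}.$$
Hence $|\psi/\widehat\psi(0)-1|\leq2.1\,e^{-\pi^2/(\beta\gamma)}$ on the real line.
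\end{proof}

This will not be useful at the points where $\rho$ is a fraction with a small denominator, nor at the zeros of $\rho'$. However, finitely many points can be neglected. Let us say that a family $(g^{(r)})_{r>0}$ in $H^1$ is \textbf{negligible} if, as $r\to0$, one has $\scal{g^{(r)}}{g^{(r)}}\to0$ and $\esper[\exp(z\mathcal Y_{g^{(r)}})]\to1$ for all real $z$. By the inequalities of Cauchy-Schwarz and Jensen, negligible families form a vector space. By uniform integrability, they satisfy $\Psi(f+g^{(r)})\to\Psi(f)$.

\begin{lemma}\label{polar}
Let $O\subset I$ be a neighbourhood of a point $t_0$. There are functions $s_r\in H^1(\R)$ supported in $O$ such that $s_r(t_0)=1$ and $(g_{s_r})$ is negligible.
\end{lemma}

\begin{proof}
Take a smooth cut-off function $\chi$ supported in $O$ and equal to $1$ near $t_0$. With $\tau=t-t_0$, set
$$s_r(t)=\frac{\chi(t)}{2\log(1/r)}\,\log\frac{\tau^2+1}{\tau^2+r^2}.$$
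Without $\chi$, the usual Hilbert transforms give $g_{s_r}'=\frac\pi{\log(1/r)}\big(\frac1{\tau^2+1}-\frac r{\tau^2+r^2}\big)$. The cut-off changes $s_r'$ by $O(1/\log\frac1r)$ in $L^2(\R)$. So $\|(g_{s_r}+\pi f_r)'\|_2=O(1/\log\frac1r)$, and both parts of Proposition \ref{apriori} give the convergence of the exponential moments. Finally, $\scal{g_{s_r}}{g_{s_r}}=-\int g_{s_r}'s_r=O(1/\log\frac1r)$.
\end{proof}

\begin{proposition}[Identification of the Laplace transform]\label{one}
The function $\Psi$ is identically equal to $1$.
\end{proposition}

\begin{proof}
Let $J\subset I$ be a compact interval on which $\rho'$ does not vanish, and at whose endpoints $\rho$ is rational. Consider two fractions $p'/q'<p''/q''$ of $\rho(J)$ such that $p''q'-p'q''=1$, and their mediant $p/q=(p'+p'')/(q'+q'')$. The \textbf{Farey tent}
$$s_{p/q}=\mathbf 1_J\,\max\big(0,\min(q'\rho-p',\,p''-q''\rho)\big)$$
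is an admissible shift with three places. It has height $1/q$, Lipschitz constant $O(q)$, and a support of length $O(1/(q'q''))=O(1/q)$. By \eqref{cheb},
$$\scal{g_{s_{p/q}}}{g_{s_{p/q}}}\leq\frac Cq\int_\R\frac{\min(q|u|,1/q)^2}{u^2}\,du\leq\frac{C_J}q.$$

Let $n$ be large, and let $F_n$ be the finite set of points of $J$ where $\rho$ is a fraction with denominator at most $n$. Two consecutive such fractions satisfy $p''q'-p'q''=1$, and all the fractions between them are obtained by taking mediants repeatedly. So the tents with $q>n$ span the space of continuous functions on $J$ that vanish on $F_n$ and are piecewise affine in $\rho$, with rational nodes. This space is dense in the space of $H^1$ functions supported in $J$ and vanishing on $F_n$. We apply Lemma \ref{poisson} to one tent after the other, and we pass to the limit. For every $s$ in the latter space and every $f$,
\begin{equation}\label{almost}
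|\log\Psi(f+g_s)-\log\Psi(f)|\leq\eps_n=\sum_{q>n}5q\,e^{-\pi^2q/(\beta C_J)}.
\end{equation}

Now let $s\in H^1(\R)$ be any function supported in $J$. By subtracting a fixed linear combination of the functions of Lemma \ref{polar}, with small disjoint supports, we make it vanish on $F_n$. Letting $r\to0$, we see that \eqref{almost} holds for $s$. Since $\eps_n\to0$,
\begin{equation}\label{invariant}
\Psi(f+g_s)=\Psi(f)\qquad\text{for all }f\in H^1.
\end{equation}
By additivity and continuity, \eqref{invariant} extends to the functions $s$ with compact support in $I$ that vanish at the zeros of $\rho'$. These zeros are isolated, so a second use of Lemma \ref{polar} gives \eqref{invariant} for all $s\in\mathscr C_c^\infty(I)$. In particular, $\Psi(g_s)=\Psi(0)=1$.

It remains to see that the derivatives $g_s'$, $s\in\mathscr C_c^\infty(I)$, are dense in $L^2(I)$. If $\psi\in L^2(I)$ is orthogonal to them, then $\mathrm{p.v.}\int_I\frac{\psi(t)\,dt}{t-u}$ is almost everywhere constant on $I$. The solutions of this airfoil equation in $\bigcup_{p>1}L^p(I)$ are the affine functions divided by $\sqrt{(t-t_-)(t_+-t)}$, see \cite[\S4.3]{Tri57}. Among them, only $0$ is square integrable.
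\end{proof}\bigskip

\section{The central limit theorem at every temperature}\label{final}
We can now come back from the symmetrized variables to the linear statistics themselves.

\begin{theorem}[Central limit theorem for lattice log-g��ses]\label{global}
Let $\beta>0$, and assume \textup{(H1)-(H3)}. For any $f\in H^1([0,b])$, under the measure \eqref{gas},
$$\sum_{i=1}^Nf\left(\frac{\ell_i}N\right)-\esper\left[\sum_{i=1}^Nf\left(\frac{\ell_i}N\right)\right]\ \longrightarrow\ \mathcal N\left(0,\ \frac1{2\beta}\sum_{k\geq1}k\,f_k^2\right),$$
where the $f_k$ are the Chebyshev coefficients of $f$ on the band. The convergence holds in law and for all exponential moments, jointly for any finite family of test functions. The same is true of the variables $X_f-\esper[X_f]$.
\end{theorem}

\begin{proof}
By Proposition \ref{one} applied to the multiples of $f$, the variable $\mathcal Y_f$ is gaussian with variance $2\scal ff/\beta$. It is the difference of two independent copies of the centered variable $\mathcal X_f$. By Cram\'er's decomposition theorem (\cite{Cra36}), $\mathcal X_f$ is gaussian, with variance $\scal ff/\beta$. This limit does not depend on the subsequence chosen in \S\ref{moments}, and joint convergence follows by linearity.

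Lastly, let $F(x)$ be the difference between $f(x/N)$ and the average of $f(\cdot/N)$ on $[x,x+1]$. The quantity $\|F\|$ of Proposition \ref{apriori} is at most $2\|f'\|_2$, and it goes to $0$ if $f$ is smooth. So it goes to $0$ for every $f\in H^1$, and one may replace $X_f$ by $\sum_if(\ell_i/N)$.
\end{proof}\bigskip

Let $U_k$ be the Chebyshev polynomials of the second kind, with the normalization $U_{k-1}(2\cos\theta)=\sin k\theta/\sin\theta$ of \cite{Mel10}.

\begin{corollary}[Kerov's theorem for the $\beta$-Plancherel and $\beta$-Schur-Weyl measures]\label{kerov}
Fix $\beta>0$ and $c\geq0$. Under $\mathrm M_{L,c,\beta}$, as $L\to\infty$, the random variables
$$\xi_k^{(L)}=\frac12\int_\R U_{k-1}(y-c)\,\big(\lambda(Ly)-\esper[\lambda(Ly)]\big)\,dy,\qquad k\geq1,$$
converge in finite-dimensional laws to independent centered gaussian variables $\xi_k$ of variance $\frac2{\beta k}$. In other words, against polynomial test functions, half the centered profile converges to the generalized process
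$$c+2\cos\theta\ \longmapsto\ \frac1\pi\sum_{k\geq1}\xi_k\,\sin k\theta,$$
supported in $[c-2,c+2]$.
\end{corollary}

\begin{proof}
By \eqref{tail}, the conditioning of Proposition \ref{examples} changes the laws and the expectations of these integrals by $o(1)$. After conditioning, $\lambda(u)+2D(u+N)$ is deterministic. So $\xi_k^{(L)}=X_f-\esper[X_f]$, where $f(t)=P_k(N(t-1)/L)$ and $P_k'(y)=U_{k-1}(y-c)$. These test functions converge in $H^1$, and their limit equals $\frac2k\cos k\theta$ on the band, up to a constant. Theorem \ref{global} and Proposition \ref{apriori} give the result.
\end{proof}

The first variable is $\xi_1^{(L)}=(|\lambda|-\esper|\lambda|)/L$. Hence, if one conditions the size to be within $\eps L$ of its mean, for any fixed $\eps>0$, the limits $(\xi_k)_{k\geq2}$ are unchanged. They form Kerov's process multiplied by $\sqrt{2/\beta}$, in agreement with \cite{Ker93,Mel10} for $\beta=2$ and with \cite{Mel11} for $\beta=1$. Our method does not reach a single prescribed size, because a move changes the number of boxes. It also says nothing about an interval on which $\rho$ is constant, since every admissible shift is constant there. This is the situation in which pinning is known to occur for the discrete gaussian chain.\bigskip

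\end{document}
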